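\documentclass[a4paper]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cX}{\mathcal{X}}
\allowdisplaybreaks
\title[Mixing for locally damped stochastic Schr\"odinger equations]{Resonance-based coupling for locally damped stochastic Schr\"odinger equations. Unique ergodicity and long-time mixing bounds.}
\author{Claude}
\date{Autonomous unpublished manuscript}
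\begin{document}

\begin{abstract}
We study the defocusing nonlinear Schr\"odinger equation on $\T^d$, $d\le3$, when the damping and a white-in-time forcing both act on a small part of the torus. The nonlinearity is any odd power for $d\le2$ and cubic for $d=3$. The damping may be arbitrarily weak and confined to thin layers around $d$ coordinate hyperplanes. The noise may be confined to a single thin layer and driven by only $d+1$ complex Brownian motions.
We prove that the equation has exactly one invariant measure on $H^1$, and that the law of every solution converges to it at a stretched exponential rate in the dual-Lipschitz distance of $H^1$.
The central estimate says that the linearized flow contracts high frequencies by a factor that does not depend on the solution. It is obtained with the stochastic form of the \emph{regularity-compensation oscillation} (RCO) technique, which was devised for the long-time error analysis of numerical integrators. The low frequencies are controlled through the noise.
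The mixing results known to us for locally damped Schr\"odinger equations require both a bounded noise and one space dimension. Both restrictions are removed here.
\end{abstract}
\maketitle

\section{Introduction}
This paper concerns the stochastic Schr\"odinger equation
\begin{equation}\label{SSE}
du=\big(\ii\Delta u-a(x)u-\ii|u|^{2q}u\big)\,dt+\sum_{j=0}^m\phi_j(x)\,dB_j(t),\qquad x\in\T^d,
\end{equation}
with $u(0)=u_0\in H^1(\T^d)$. Here $a\ge0$ is a damping coefficient, the $\phi_j$ are smooth profiles and the $B_j$ are independent complex Brownian motions. The hypotheses on $q$, $a$ and $\phi_j$ are given in Section 2.

We are interested in the case where $a$ and the $\phi_j$ vanish on most of the torus. Then \eqref{SSE} describes a Hamiltonian medium that receives energy from a few localized random sources and loses it in absorbing layers. The basic question is whether such a medium has a unique statistically steady state, and how fast it forgets its initial condition.

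For parabolic equations there is a rich theory. It covers highly degenerate white noise \cite{MP,HM,HM2}, bounded degenerate or localized noise \cite{Sh,KNS} and localized white noise \cite{LXZ}; see also the monograph \cite{KS}. Schr\"odinger equations have no smoothing, and progress has been slower. Debussche and Odasso \cite{DO} proved polynomial mixing for the cubic equation on an interval, with constant damping and sufficiently many forced modes. Nersesyan and Pan \cite{NP} treated the real line. Liu, Lu and Shi \cite{LLS} obtained polynomial mixing for the three-dimensional damped cubic equation with degenerate noise. We refer to \cite{GMR} and \cite{LL} for the KdV and wave equations.

Local damping was considered for wave equations in \cite{LWXZZ}. For Schr\"odinger equations on the circle, exponential mixing with local damping was proved by Chen, Xiang, Zhang and Zhao \cite{CXZZ} for a bounded localized noise acting on sufficiently many modes. Chen, Xiang and Zhang \cite{CXZ} proved it for a bounded noise on two Fourier modes.

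These two results are one-dimensional, and they use the boundedness of the noise to reduce the dynamics to a compact invariant set. The white-noise results, as far as we know, all require a damping that acts on the whole domain. For the locally damped equation \eqref{SSE} we are not aware of a proof of uniqueness of the invariant measure, even for $d=1$.

Our aim is to prove uniqueness and mixing for \eqref{SSE} in dimensions $d\le3$.

The main tool comes from numerical analysis. The RCO technique \cite{BCF,FMS} bounds accumulated local errors by passing to a twisted variable, cutting the frequencies and summing the non-resonant phases by parts. Di Giovacchino \cite{DG} extended it to stochastic Schr\"odinger equations, by splitting the increments of the solution into a drift part and a noise part. We apply this mechanism to a different object. If $\xi$ solves the linearization of \eqref{SSE}, then
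\begin{equation}\label{intro}
\frac12\frac{d}{dt}\int|\xi|^2=-\int a|\xi|^2+\operatorname{Im}\int b\,\bar\xi^{\,2},\qquad b=q|u|^{2q-2}u^2 .
\end{equation}
The last term is the only source of instability. It can be much larger than the damping, and it is present where $a=0$. In the twisted variable, however, it oscillates with the phase $|k|^2+|l|^2$, which is never resonant at high frequencies. The RCO argument turns this into smallness, although $b$ is neither differentiable in time nor known to be bounded. Our estimate must hold path by path, because our controls anticipate the noise. We therefore measure the noise increments in a H\"older norm, where \cite{DG} uses a martingale inequality.

Our results are the following.
\begin{itemize}
\item Equation \eqref{SSE} has a unique invariant measure $\mu$ on $H^1$, and
\[
\Big|\EE f(u(t))-\int f\,d\mu\Big|\le C_f\,(1+\|u_0\|_{H^1})\,e^{-ct^\theta}
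\]
for some $c,\theta>0$ and all bounded Lipschitz functions $f$ on $H^1$ (Theorem \ref{main}). The supports of the damping and of the noise may have arbitrarily small measure. No relation between their sizes is required.
\item The linearized flow contracts high frequencies by a factor $\lambda<1$ that depends only on $a$ (Propositions \ref{rco} and \ref{conseq}). The same estimate upgrades convergence in $L^2$ to convergence in $H^1$.
\item For almost every noise path, the linearized equation is approximately controllable by $d+1$ complex controls supported in one thin layer (Proposition \ref{dense}).
\end{itemize}

Several other ingredients have known origins. Shifting the noise to cancel the unstable part of the linearization goes back to \cite{HM,Sh,KNS}. Its use when the linearization is a contraction plus a compact operator is due to \cite{CXZ}; see also \cite{LL,LLS}. Generating new directions from the roughness of Brownian paths follows \cite{MP,HM2,FS}. Uniform energy decay for the deterministic equation with absorbing layers was studied in \cite{LM}. Our unique continuation lemma uses the linear exponential weights of \cite{KPV,IK}.

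Section 2 fixes the assumptions and the notation. Section 3 contains the a priori bounds, and Section 4 the analysis of the linearized equation. The coupling is constructed in Section 5, where the main theorem is proved.

\section{Setting and notation}
Let $\T^d=(\mathbb R/2\pi\mathbb Z)^d$ and $F(u)=|u|^{2q}u$. The following two assumptions are in force throughout.

\begin{assumption}\label{assa}
We have $d\in\{1,2,3\}$ and $q\in\mathbb N^+$, with $q=1$ if $d=3$. The function $a\in C^\infty(\T^d)$ is nonnegative. There are $c_1,\dots,c_d$ such that $a>0$ on each hyperplane $\{x_j=c_j\}$.
\end{assumption}

\begin{assumption}\label{assn}
The profiles $\phi_0,\dots,\phi_m$ belong to $C^\infty(\T^d;\mathbb C)$. Their complex linear span contains
\[
\chi,\quad \chi e^{\ii x_1},\quad\dots,\quad\chi e^{\ii x_d},
\]
where $\chi$ is smooth, real-valued and has no zero on some hyperplane $\{x_1=c_0\}$.
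\end{assumption}

\begin{remark}
For $d=1$, the conditions on $a\ge0$ and $\chi$ only say that neither vanishes identically. Their supports may be disjoint. In any dimension, the choice $\chi=1$, $m=d$ gives a noise on $d+1$ Fourier modes.
\end{remark}

We regard $L^2=L^2(\T^d;\mathbb C)$ as a real Hilbert space, with scalar product $\langle f,g\rangle=\operatorname{Re}\int f\bar g$ and norm $\|\cdot\|$. We put $\|f\|_{H^r}=\|\langle\nabla\rangle^rf\|$, where $\langle\nabla\rangle=(1-\Delta)^{1/2}$. The H\"older spaces are denoted by $C^s$, and $P_N$ is the projection on the frequencies $|k|\le N$. We write $L^rZ$ for $L^r(0,1;Z)$. Unless they are explicitly fixed, $C,c,K,\kappa$ are positive constants that may change from line to line. They depend only on the coefficients of \eqref{SSE}.

We use the Strichartz estimate of Bourgain and Demeter \cite[Theorem 2.4]{BD}. For $p\ge2(d+2)/d$, $\epsilon>0$ and $N\ge1$,
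\[
\|e^{\ii t\Delta}P_Nf\|_{L^p((0,1)\times\T^d)}\le C_{p,\epsilon}N^{\frac d2-\frac{d+2}p+\epsilon}\|f\|.
\]
Fix $p=10/3$ if $d=3$, and $p=4q+2$ if $d\le2$. Then $p>2q$, and we can fix $s\in(0,1)$ with $d/2-2/p+2s<1$. Bernstein's inequality and a dyadic summation give
\begin{equation}\label{str}
\|e^{\ii t\Delta}f\|_{L^pC^s}\le C\|f\|_{H^{1-s}}.
\end{equation}
With $n=\|u\|_\infty+\|v\|_\infty$, we have
\begin{equation}\label{F}
\begin{aligned}
\|F(u)-F(v)\|&\le Cn^{2q}\|u-v\|,\\
\|F(u)-F(v)\|_{H^1}&\le Cn^{2q}\|u-v\|_{H^1}+Cn^{2q-1}\|u-v\|_\infty\|v\|_{H^1}.
\end{aligned}
\end{equation}
Mollifying at scale $r\le1$ gives $\|f\|_\infty\le Cr^s\|f\|_{C^s}+Cr^{-1-d/2}\|f\|_{H^{-1}}$. Hence
\begin{equation}\label{interp}
\|f\|_\infty\le C\|f\|_{H^{-1}}^{\sigma}\|f\|_{C^s}^{1-\sigma},\qquad \sigma=\frac{s}{s+1+d/2}.
\end{equation}

Choose $r>0$ such that $a>0$ on the closed layers $|x_j-c_j|\le r$. Let $X_j(x)=\varphi(x_j-c_j)$, where $\varphi$ is smooth and periodic, with $\varphi'=1$ outside $(-r,r)$. The vector field $X$ satisfies
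\begin{equation}\label{X}
|DX-I|+|\Delta\operatorname{div}X|\le Ca\qquad\text{on }\T^d.
\end{equation}
Let $\cM(u)=\operatorname{Im}\int\bar u\,X\cdot\nabla u$ be the associated Morawetz functional. Integration by parts gives
\begin{equation}\label{M1}
|\cM(u)|\le C\|u\|\|u\|_{H^1},\qquad|\cM'(u)[f]|\le C\|u\|\|f\|_{H^1},
\end{equation}
and, for smooth $u$,
\begin{equation}\label{M2}
\begin{aligned}
\cM'(u)[\ii\Delta u]&=2\int\sum_j\partial_jX_j|\partial_ju|^2-\frac12\int(\Delta\operatorname{div}X)|u|^2\\
&\ge2\|\nabla u\|^2-C\int a\,(|\nabla u|^2+|u|^2).
\end{aligned}
\end{equation}

Let $\cX$ be the closure in $C^{1/4}([0,1];\mathbb C^{m+1})$ of the smooth paths starting at $0$. This is a separable Banach space. The law $\PP$ of $(B_0,\dots,B_m)$ is a Gaussian measure on $\cX$ with full support. Its Cameron--Martin space is $\cH=\{h:h(0)=0,\ \dot h\in L^2\}$, with norm $|h|_\cH=\|\dot h\|_{L^2}$. We write $\Phi z=\sum_jz_j\phi_j$ for $z\in\mathbb C^{m+1}$.

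For $\omega\in\cX$, a solution on $[0,T]\subset[0,1]$ is a function $u=y+\Phi\omega$ with $y\in C([0,T];H^1)\cap L^p(0,T;C^s)$ and
\begin{equation}\label{mild}
y(t)=e^{\ii t\Delta}u_0+\int_0^te^{\ii(t-r)\Delta}\big(\ii\Delta\Phi\omega-au-\ii F(u)\big)(r)\,dr.
\end{equation}
We call $y$ the drift part of $u$. When $\omega$ is a Brownian path, $u$ is the mild solution of \eqref{SSE}.

\section{A priori bounds for the locally damped equation}
\subsection{Pathwise solutions}
Let $\cD\subset H^1\times\cX$ be the set of data $(u_0,\omega)$ for which a solution exists on $[0,1]$. On $\cD$ we put
\[
S(u_0,\omega)=u(1),\qquad\Lambda(u_0,\omega)=1+\|\omega\|_\cX+\|u\|_{L^\infty H^1}+\|u\|_{L^pC^s}.
\]

\begin{lemma}\label{wp}
{\rm(i)} Every $(u_0,\omega)$ has a unique maximal solution. It can be continued as long as either $\|u(t)\|_{H^1}$ or $\int_0^t\|u\|_\infty^{2q}$ stays bounded. On $\cD$,
\begin{equation}\label{poly}
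\Lambda\le C\big(1+\|\omega\|_\cX+\|u\|_{L^\infty H^1}\big)^K.
\end{equation}

{\rm(ii)} Let $(u_0,\omega)\in\cD$. Suppose that $u_0^n$ is bounded in $H^1$, that $u_0^n\to u_0$ in $L^2$, and that $\omega^n\to\omega$ in $\cX$. Then $(u_0^n,\omega^n)\in\cD$ for large $n$. The solutions $u^n$ are bounded in $L^\infty H^1$ and converge to $u$ in $L^\infty L^2\cap L^pC^s$. If $(\tilde u_0^n,\tilde\omega^n)$ is a second such sequence and $u_0^n-\tilde u_0^n\to0$ in $H^1$, then $u^n-\tilde u^n\to0$ in $L^\infty H^1$.
\end{lemma}
\begin{proof}
(i) We argue as in \cite{BGT}. Let $I$ be an interval of length $\tau$, and suppose that $1+\|\omega\|_\cX+\|u\|_{H^1}\le R$ at its left endpoint. By \eqref{str}, \eqref{F} and Minkowski's inequality, the norm of the Duhamel expression in $L^\infty(I;H^1)\cap L^p(I;C^s)$ is at most
\[
CR+C\big(\tau+\tau^{1-2q/p}\|u\|_{L^p(I;L^\infty)}^{2q}\big)\|u\|_{L^\infty(I;H^1)}.
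\]
For $\tau\le cR^{-K}$, the Duhamel map therefore preserves a ball of radius $CR$. By \eqref{F} it is a contraction for the $L^\infty(I;L^2)$ distance, in which this ball is complete. Uniqueness follows from \eqref{F} and Gronwall's inequality in $L^2$. Gronwall's inequality in $H^1$ bounds $\|u(t)\|_{H^1}$ in terms of the data and of $\int_0^t\|u\|_\infty^{2q}$. Summing the local bounds over $CR^K$ intervals gives \eqref{poly}.

(ii) Let $T_n\le1$ be the largest time such that $\|u^n\|_{L^p(0,T_n;C^s)}\le\|u\|_{L^pC^s}+1$. On $[0,T_n]$, Gronwall's inequality shows that $u^n$ is uniformly bounded in $H^1$ and that $u^n-u\to0$ uniformly in $L^2$. The difference of the forcing terms in \eqref{mild} thus tends to zero in $L^1(0,T_n;L^2)$ and is bounded in $L^1(0,T_n;H^1)$. By interpolation it tends to zero in $L^1(0,T_n;H^{1-s})$. Also $u_0^n\to u_0$ in $H^{1-s}$. Hence \eqref{str} gives $\|u^n-u\|_{L^p(0,T_n;C^s)}\to0$, and so $T_n=1$ for large $n$. The last claim follows from the second line of \eqref{F} and Gronwall's inequality, since $u^n-\tilde u^n\to0$ in $L^pL^\infty$.
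\end{proof}

In particular, $\cD$ is open and $S$ is continuous on it. All maps defined on $\cD$ are extended by a constant outside $\cD$.

\subsection{A Lyapunov functional}
Let $H(u)=\frac12\|\nabla u\|^2+\frac1{2q+2}\int|u|^{2q+2}$. For constants $K_0,\epsilon_0>0$, define
\[
\cE(u)=H(u)+K_0\|u\|^2-\epsilon_0\cM(u),\qquad A(u)=(1+\cE(u))^{\frac1{2q+2}},
\]
and $\mathcal B_R=\{u\in H^1:A(u)\le R\}$.

\begin{proposition}\label{lyap}
One can choose $K_0,\epsilon_0,\nu>0$ such that $\cE(u)$ is comparable to $H(u)+\|u\|^2$, each $\mathcal B_R$ is compact in $L^2$, and the following holds for every $u_0\in H^1$.

{\rm(i)} We have $(u_0,0)\in\cD$ and $\cE(S(u_0,0))\le e^{-\nu}\cE(u_0)$.

{\rm(ii)} We have $(u_0,\omega)\in\cD$ for almost every $\omega$. The variable
\[
\zeta(u_0,\omega)=1+\|\omega\|_\cX+\sup_{t\in[0,1]}\big(A(u(t))-e^{-\nu t}A(u_0)\big)_+
\]
satisfies $\EE\exp(c\zeta^2)\le2$, with $c$ independent of $u_0$.
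\end{proposition}
\begin{proof}
The computations below are justified by mollifying in $x$, since $u\in CH^1\cap L^pC^s$ and $F(u)\in L^1H^1$ on compact subintervals of the lifespan.

First let $\omega=0$. Then
\[
\frac d{dt}\|u\|^2=-2\int a|u|^2,\qquad\frac d{dt}H=-\int a\big(|\nabla u|^2+|u|^{2q+2}\big)+\frac12\int(\Delta a)|u|^2.
\]
Moreover,
\[
\cM'(u)[-\ii F(u)]=\frac q{q+1}\int(\operatorname{div}X)|u|^{2q+2},\qquad\cM'(u)[-au]=-2\operatorname{Im}\int a\,\bar u\,X\cdot\nabla u.
\]
Together with \eqref{X} and \eqref{M2}, this gives
\[
\frac d{dt}\cM\ge H-C_1\int a\big(|\nabla u|^2+|u|^{2q+2}+|u|^2\big).
\]
With $\epsilon_0=1/C_1$, we obtain
\begin{equation}\label{drift}
\frac d{dt}\cE\le-\epsilon_0H+\frac12\int(\Delta a)|u|^2-(2K_0-1)\int a|u|^2.
\end{equation}

For every $\eta>0$ there is $C_\eta$ such that
\begin{equation}\label{lap}
\Big|\int(\Delta a)|u|^2\Big|\le\eta\|u\|_{H^1}^2+C_\eta\int a|u|^2.
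\end{equation}
Otherwise, Rellich's theorem would give $u$ with $\int a|u|^2=0$ and $|\int(\Delta a)|u|^2|\ge\eta$. This is impossible, because $\Delta a=0$ almost everywhere on $\{a=0\}$. Since $a\not\equiv0$, we also have the Poincar\'e inequality $\|u\|_{H^1}^2\le C(\|\nabla u\|^2+\int a|u|^2)$.

Take $\eta$ small and then $K_0$ large. By \eqref{M1}, $\cE$ is comparable to $H+\|u\|^2$. The right-hand side of \eqref{drift} is at most $-\frac{\epsilon_0}2H-\int a|u|^2$, which is at most $-(2q+2)\nu\cE$ for some $\nu>0$. This proves (i). Since $\cE$ is weakly lower semicontinuous on $H^1$, the sets $\mathcal B_R$ are compact in $L^2$.

Now let $\omega$ be Brownian. For a fixed smooth $\phi$, integration by parts and H\"older's inequality give
\[
|\cE'(u)[\phi]|\le CA^{2q+1},\qquad|\cE''(u)[\phi,\phi]|\le CA^{2q}.
\]
By It\^o's formula and the concavity of $x\mapsto(1+x)^{1/(2q+2)}$,
\[
dA(u)\le(-\nu A(u)+C)\,dt+dM,\qquad d\langle M\rangle\le C\,dt,
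\]
for a continuous local martingale $M$. Hence
\[
A(u(t))\le e^{-\nu t}A(u_0)+C+\Big|\int_0^te^{\nu r}\,dM_r\Big|
\]
on the lifespan, and blow-up has probability zero. The exponential martingale inequality and Fernique's theorem give the bound on $\zeta$.
\end{proof}

Thus \eqref{SSE} defines a Markov process on $H^1$. Its semigroup $\mathcal P_t$ is Feller by Lemma \ref{wp}(ii). At integer times, $u_{k+1}=S(u_k,\omega_k)$ with independent paths $\omega_k$ of law $\PP$. Writing $\zeta_k=\zeta(u_k,\omega_k)$, we have
\begin{equation}\label{rec}
A(u_{k+1})\le e^{-\nu}A(u_k)+\zeta_k,\qquad\Lambda(u_k,\omega_k)\le C\big(A(u_k)+\zeta_k\big)^K.
\end{equation}
It follows that $\EE A(u(t))\le e^{-\nu t}A(u_0)+C$.

\begin{lemma}\label{irr}
For $R\ge2$ and $\delta>0$ there are $n_0\in\mathbb N$ and $r>0$ with the following property. If $u_0\in\mathcal B_R$ and $\|\omega_k\|_\cX\le r$ for all $k<n_0$, then $\cE(u_{n_0})\le\delta$.
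\end{lemma}
\begin{proof}
By compactness of $\mathcal B_R$ and Lemma \ref{wp}(ii), $\|S(u,\omega)-S(u,0)\|_{H^1}\to0$ as $\omega\to0$, uniformly in $u\in\mathcal B_R$. The functional $\cE$ is uniformly continuous on bounded subsets of $H^1$. Given $\eta>0$, we therefore have $\cE(S(u,\omega))\le e^{-\nu}\cE(u)+\eta$ on $\mathcal B_R$ for all small $\omega$. For small $\eta$ these maps preserve $\mathcal B_R$, and the claim follows by iteration.
\end{proof}

\section{The linearized equation}
Let $V$ be real, with $V,b\in L^1L^\infty$, and let $f\in L^1L^2$. The equation
\begin{equation}\label{lin}
\partial_t\xi=\ii\Delta\xi-a\xi-\ii V\xi-\ii b\bar\xi+f
\end{equation}
is well posed in $C([0,1];L^2)$. For $f=\Phi\dot h$, we write
\[
\xi(1)=J\xi(0)+\cA h.
\]
By Duhamel's formula and Gronwall's inequality, the real-linear operators $J:L^2\to L^2$ and $\cA:\cH\to L^2$ depend continuously on $(V,b)\in L^1L^\infty$ in operator norm.

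The linearization along a solution $u$ corresponds to $F'(u)\xi=V\xi+b\bar\xi$, that is,
\begin{equation}\label{coef}
V=(q+1)|u|^{2q},\qquad b=q|u|^{2q-2}u^2.
\end{equation}
Now let $u,u'$ be the solutions with data $(u_0,\omega)$ and $(u_0',\omega+h)$ in $\cD$, where $h\in\cH$. Their difference $w=u'-u$ solves \eqref{lin} with $f=\Phi\dot h$. The coefficients are the averages of \eqref{coef} over the segment from $u$ to $u'$. With $\bar\Lambda=\Lambda(u_0,\omega)+\Lambda(u_0',\omega+h)$, we get
\begin{equation}\label{growth}
\|w\|_{L^\infty L^2}\le\exp(C\bar\Lambda^{2q})\|w(0)\|\qquad\text{if }h=0.
\end{equation}

\subsection{High-frequency contraction by the RCO technique}
Let $\tau$ be the reciprocal of a positive integer. Let $b^\tau$ be the function that equals the time average of $b$ on each cell $I_j=[j\tau,(j+1)\tau)$. We put
\[
\beta=\|b\|_{L^1L^\infty},\qquad\varpi(\tau)=\|b-b^\tau\|_{L^1L^\infty}.
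\]
For a solution of \eqref{lin}, we also put $g=\partial_t\xi-\ii\Delta\xi$ and $\Xi=\|\xi\|_{L^\infty L^2}+\|g\|_{L^1L^2}$.

\begin{proposition}\label{rco}
There are $\lambda\in(0,1)$ and $C$, depending only on $a$, such that every solution of \eqref{lin} satisfies, for all such $\tau$ and all $N\ge1$,
\[
\|\xi(1)\|^2\le\lambda^2\|\xi(0)\|^2+C\,\Xi\Big[\Big(\varpi(\tau)+\frac{\beta}{\tau\sqrt N}\Big)\Xi+(1+\beta N)\|\xi\|_{L^\infty H^{-1}}+\|f\|_{L^1L^2}\Big].
\]
\end{proposition}
\begin{proof}
We first bound $I(t)=\int_0^t\int b\,\bar\xi^{\,2}$. Replacing $b$ by $b^\tau$ changes $I(t)$ by at most $\varpi(\tau)\Xi^2$. Let $b^j$ be the value of $b^\tau$ on $I_j$, and let $v=e^{-\ii t\Delta}\xi$ be the twisted variable. Then $\|\partial_tv\|=\|g\|$, and
\begin{equation}\label{four}
\int b^j\,\bar\xi^{\,2}\,dx=(2\pi)^d\sum_{k,l}\widehat{b^j}_{k+l}\;\overline{\hat v_k\hat v_l}\;e^{\ii t(|k|^2+|l|^2)}.
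\end{equation}
We may assume that the sum is finite, by working with $P_L\xi$ and letting $L\to\infty$ at the end.

The terms with $|k|,|l|\le N$ add up to $\int b^j\,(\overline{P_N\xi})^2$. Their total contribution to $I(t)$ is at most $2\beta N\,\Xi\,\|\xi\|_{L^\infty H^{-1}}$.

In the remaining terms we integrate the phase by parts on $I_j\cap[0,t]$. This divides the coefficients by $|k|^2+|l|^2$. Since $d\le3$,
\[
\sum_{\max(|k|,|l|)>N}\frac{|\widehat{b^j}_{k+l}|^2}{(|k|^2+|l|^2)^2}\le C\|b^j\|^2\sum_{|k|>N}|k|^{-4}\le\frac CN\|b^j\|^2.
\]
By the Cauchy--Schwarz inequality, the boundary terms and the terms containing $\partial_tv$ are bounded by $CN^{-1/2}\|b^j\|\,\Xi^2$. Since $\sum_j\|b^j\|\le C\beta/\tau$, we arrive at
\begin{equation}\label{osc}
\sup_{t\in[0,1]}|I(t)|\le C\Big(\varpi(\tau)+\frac\beta{\tau\sqrt N}\Big)\Xi^2+C\beta N\,\Xi\,\|\xi\|_{L^\infty H^{-1}}.
\end{equation}

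Next we show that the damping sees the high frequencies. The function $\eta=\langle\nabla\rangle^{-1}\xi$ solves $\partial_t\eta=\ii\Delta\eta+\langle\nabla\rangle^{-1}g$. Integrating $\frac d{dt}\cM(\eta)$ and using \eqref{M1} and \eqref{M2}, we find
\[
2\int_0^1\|\nabla\eta\|^2\le C\int_0^1\!\!\int a|\nabla\eta|^2+C\,\Xi\,\|\xi\|_{L^\infty H^{-1}}.
\]
Here $\|\nabla\eta\|^2=\|\xi\|^2-\|\eta\|^2$ and $\|\eta\|=\|\xi\|_{H^{-1}}$. The commutator $[\langle\nabla\rangle,a]$ is bounded on $L^2$, so
\[
\int a|\nabla\eta|^2=\langle\xi,\langle\nabla\rangle(a\eta)\rangle+O(\|\eta\|^2)=\int a|\xi|^2+O(\|\xi\|\|\eta\|).
\]
Hence, for some $C_2>0$ depending only on $a$,
\begin{equation}\label{obs}
\int_0^1\|\xi\|^2\le2C_2\int_0^1\!\!\int a|\xi|^2+C\,\Xi\,\|\xi\|_{L^\infty H^{-1}}.
\end{equation}

Finally, since $V$ is real,
\[
\|\xi(t)\|^2=\|\xi(0)\|^2-2\int_0^t\!\!\int a|\xi|^2+r(t),\qquad r(t)=2\operatorname{Im}I(t)+2\int_0^t\langle f,\xi\rangle.
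\]
Let $r_*=\sup_t|r(t)|$. This identity implies
\[
\|\xi(1)\|^2\le\int_0^1\|\xi\|^2+2r_*,\qquad2\int_0^1\!\!\int a|\xi|^2\le\|\xi(0)\|^2-\|\xi(1)\|^2+r_*.
\]
Inserting both in \eqref{obs} gives
\[
(1+C_2)\|\xi(1)\|^2\le C_2\|\xi(0)\|^2+Cr_*+C\,\Xi\,\|\xi\|_{L^\infty H^{-1}}.
\]
By \eqref{osc}, the result follows with $\lambda^2=C_2/(1+C_2)$.
\end{proof}

We now apply this estimate along the solutions of \eqref{SSE}.

\begin{proposition}\label{conseq}
{\rm(i)} Along every solution with data in $\cD$,
\[
\limsup_{M\to\infty}\|J(I-P_M)\|_{L^2\to L^2}\le\lambda.
\]

{\rm(ii)} Let $w=u'-u$, $h$ and $\bar\Lambda$ be as above, and suppose that $\delta:=\|w\|_{L^\infty L^2}+|h|_\cH\le1$. Then
\[
\|\nabla w(1)\|^2\le\lambda^2\|\nabla w(0)\|^2+C\bar\Lambda^K\delta^\kappa.
\]
\end{proposition}
\begin{proof}
We first estimate $\varpi(\tau)$ for the coefficient $b$ in \eqref{coef}. Split the increments of $u=y+\Phi\omega$ into their drift and noise parts. Since $\partial_ty=\ii\Delta u-au-\ii F(u)$, we have
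\begin{equation}\label{incr}
\|y(t)-y(r)\|_{H^{-1}}\le C\Lambda^K|t-r|,\qquad\|\Phi\omega(t)-\Phi\omega(r)\|_{H^{-1}}\le C\Lambda|t-r|^{1/4}.
\end{equation}
By \eqref{interp},
\[
\|b(t)-b(r)\|_\infty\le C\Lambda^K|t-r|^{\sigma/4}\big(\|u(t)\|_{C^s}+\|u(r)\|_{C^s}\big)^{2q-\sigma}.
\]
As $p>2q$, it follows that
\begin{equation}\label{varpi}
\varpi(\tau)\le\sum_j\frac1\tau\int_{I_j}\int_{I_j}\|b(t)-b(r)\|_\infty\,dr\,dt\le C\Lambda^K\tau^{\sigma/4}.
\end{equation}

(i) Let $\xi^n$ solve \eqref{lin} with $f=0$, where $\|\xi^n(0)\|\le1$ and $\xi^n(0)\rightharpoonup0$. The corresponding quantities $\Xi$ are bounded. For each $t$ we have $\xi^n(t)\rightharpoonup0$ in $L^2$, so $\xi^n(t)\to0$ in $H^{-1}$. Also,
\begin{equation}\label{equi}
\|\xi(t)-\xi(r)\|_{H^{-1}}\le C|t-r|^{1/2}\|\xi(r)\|+\int_r^t\|g\|\qquad(r<t),
\end{equation}
so the $\xi^n$ are equicontinuous in $H^{-1}$. Hence $\|\xi^n\|_{L^\infty H^{-1}}\to0$. In Proposition \ref{rco}, let $n\to\infty$, then $N\to\infty$, then $\tau\to0$. This gives $\limsup_n\|\xi^n(1)\|\le\lambda$, which implies (i).

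(ii) We may assume $\delta>0$. The function $\xi=\partial_jw$ solves \eqref{lin} with the coefficients \eqref{coef} and
\[
f=-(\partial_ja)w-\ii\big(F'(u')-F'(u)\big)\partial_ju'+\partial_j\Phi\dot h.
\]
By \eqref{interp}, $\|f\|_{L^1L^2}\le C\bar\Lambda^K\delta^\sigma$. Moreover $\|\xi\|_{L^\infty H^{-1}}\le\delta$ and $\Xi+\beta\le C\bar\Lambda^K$. Apply Proposition \ref{rco} with $N=\delta^{-1/2}$ and $1/\tau=\lceil\delta^{-1/8}\rceil$, use \eqref{varpi}, and sum over $j$.
\end{proof}

\subsection{Control of the low frequencies by a localized noise}
We begin with unique continuation from a single layer.

\begin{lemma}\label{uc}
Let $\rho\in C([0,1];L^2)$ solve $\partial_t\rho=\ii\Delta\rho+g$, where $|g(t,x)|\le\Theta(t)|\rho(t,x)|$ and $\Theta\in L^1(0,1)$. If $\rho(t)$ vanishes for all $t$ on a fixed neighbourhood of $\{x_1=c_0\}$, then $\rho=0$.
\end{lemma}
\begin{proof}
Take $c_0=0$. Cut the torus along $\{x_1=0\}$ and extend by zero. Then $\rho$ solves the same equation on $\mathbb R\times\T^{d-1}$, with support in $0<x_1<2\pi$.

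Suppose that $\rho(t_0)\ne0$ for some $t_0\in(0,1)$. Choose $I=[t_0-r,t_0+r]\subset[0,1]$ with $\int_I\Theta\le1/4$. Put
\[
\psi(t,x)=x_1-L(t-t_0)^2,\qquad Lr^2=2\pi+1,\qquad M=Lr.
\]
Let $\psi_*$ be the maximum of $\psi$ on the support of $\rho$ in $I\times\mathbb R\times\T^{d-1}$. Then $\psi_*\ge0$. At the endpoints of $I$ we have $\psi\le-1$ on this support.

For $\gamma>0$, let $z=e^{\gamma\psi}\rho$ and $m_\gamma=\sup_{t\in I}\|z(t)\|$. For every $\eta>0$, the function $\rho$ is nonzero on a subset of $\{\psi>\psi_*-\eta/2\}$ of positive measure. Therefore
\begin{equation}\label{small}
e^{\gamma(\psi_*-\eta)}=o(m_\gamma)\qquad\text{as }\gamma\to\infty.
\end{equation}
In particular, $\|z(t_0\pm r)\|\le Ce^{-\gamma}=o(m_\gamma)$.

The spatial Fourier transform of $z$, with frequency $k\in\mathbb R\times\mathbb Z^{d-1}$, satisfies
\[
\partial_t\hat z=\big[\gamma(2k_1+\partial_t\psi)+\ii(\gamma^2-|k|^2)\big]\hat z+\widehat{e^{\gamma\psi}g},\qquad|\partial_t\psi|\le2M.
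\]
The real part of the bracket is nonpositive for $k_1\le-M$ and nonnegative for $k_1\ge M$. Integrate forward from $t_0-r$ in the first case and backward from $t_0+r$ in the second. With the unitary normalization of the Fourier transform, we obtain for $t\in I$
\[
\|\mathbf 1_{|k_1|\ge M}\hat z(t)\|\le\|z(t_0-r)\|+\|z(t_0+r)\|+m_\gamma\int_I\Theta\le\tfrac14m_\gamma+o(m_\gamma).
\]

For the other frequencies, split $z(t)$ according to whether $\psi\ge\psi_*-\eta$ or not. The first piece is supported in a layer of width $\eta$ in $x_1$. By the Cauchy--Schwarz inequality, its part with $|k_1|<M$ has norm at most $(M\eta/\pi)^{1/2}m_\gamma$. The second piece has norm $o(m_\gamma)$, uniformly in $t$, by \eqref{small}. For small $\eta$ we conclude that $m_\gamma\le\frac12m_\gamma+o(m_\gamma)$, a contradiction.
\end{proof}

\begin{proposition}\label{dense}
There is a set $\cX_*\subset\cX$ of probability one such that, for all $(u_0,\omega)\in\cD$ with $\omega\in\cX_*$, the operator $\cA$ associated with \eqref{coef} has dense range in $L^2$.
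\end{proposition}
\begin{proof}
Let $\mathcal L$ range over the real linear forms of norm one on $\mathbb C^{m+1}$, and put
\[
Q_n(t,\omega)=\inf_{\mathcal L}\;n^{3/2}\int_0^{1/n}\big|\mathcal L(\omega(t+r)-\omega(t))\big|\,dr.
\]
By scaling, the law of $Q_n(t,\cdot)$ does not depend on $n>1/(1-t)$. This law has unbounded support. Indeed, the functional is continuous, homogeneous, and positive on any path whose real components are linearly independent functions. So $\limsup_nQ_n(t,\cdot)$ exceeds any given level with positive probability. By Blumenthal's zero--one law it is infinite almost surely. By Fubini's theorem, the set $\cX_*$ of paths with $\limsup_nQ_n(t,\omega)=\infty$ for almost every $t$ has probability one.

Fix $(u_0,\omega)\in\cD$ with $\omega\in\cX_*$, and let $\rho_1$ be orthogonal to the range of $\cA$. Solve the adjoint equation
\begin{equation}\label{adj}
\partial_t\rho=\ii\Delta\rho+a\rho-\ii V\rho+\ii b\bar\rho,\qquad\rho(1)=\rho_1.
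\end{equation}
Then $\langle\rho_1,\cA h\rangle=\int_0^1\langle\rho,\Phi\dot h\rangle$. Hence $\langle\rho(t),\Phi z\rangle=0$ for all $t$ and all $z\in\mathbb C^{m+1}$.

Let $P(x,u)$ be a polynomial in $u,\bar u$ of degree at most $2q$, with smooth coefficients. The map $t\mapsto P(u(t))$ is continuous in $L^2$, since $H^1\subset L^{4q}$. We claim that
\begin{equation}\label{claim}
\langle\rho(t),P(u(t))\rangle=0\ \ \forall t\quad\Longrightarrow\quad\langle\rho(t),P'(u(t))[\Phi z]\rangle=0\ \ \forall t,z.
\end{equation}
Let $t$ be a Lebesgue point of $\|u\|_\infty^{2q}$ at which $u(t)\in L^\infty$ and $\limsup_nQ_n(t,\omega)=\infty$. Almost every $t$ has these properties. Put $Z_r=\Phi(\omega(t+r)-\omega(t))$, which is $O(r^{1/4})$ in every $C^k$ norm. Then
\begin{align*}
0={}&\langle\rho(t+r),P(u(t+r))-P(u(t)+Z_r)\rangle+\langle\rho(t+r)-\rho(t),P(u(t)+Z_r)\rangle\\
&+\langle\rho(t),P(u(t)+Z_r)-P(u(t))\rangle.
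\end{align*}
The constants in the next three bounds may depend on $t$, $u$, $\rho$ and $P$.
\begin{itemize}
\item By \eqref{incr} and the $H^1$ bound, $\|y(t+r)-y(t)\|=O(r^{1/2})$. So the first term is $O\big(r^{1/2}(1+\|u(t+r)\|_\infty^{2q})\big)$.
\item The bound \eqref{equi} applies to $\rho$ and gives $\|\rho(t+r)-\rho(t)\|_{H^{-1}}=O(r^{1/2})$. Since $H^1\cap L^\infty$ is an algebra, the second term is $O(r^{1/2})$.
\item The third term equals $\langle\rho(t),P'(u(t))[Z_r]\rangle+O(r^{1/2})$.
\end{itemize}
Integrating over $r\in(0,1/n)$, we find that
\[
n^{3/2}\int_0^{1/n}\big|\langle\rho(t),P'(u(t))[Z_r]\rangle\big|\,dr
\]
stays bounded. As $\limsup_nQ_n=\infty$, the linear form $z\mapsto\langle\rho(t),P'(u(t))[\Phi z]\rangle$ must vanish. By continuity in $t$, this proves \eqref{claim}.

Let $\cG$ be the complex vector space of smooth functions $g$ with $\int\rho(t)\bar g=0$ for all $t$. It contains $\chi$. For $g\in\cG$, differentiating $\langle\rho(t),g\rangle=0$ gives
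\[
\langle\rho(t),\ii\Delta g-ag-\ii F'(u(t))g\rangle=0\qquad\text{for all }t.
\]
Apply \eqref{claim} $2q$ times in the direction $Z=\Phi z$. Since $F'$ is homogeneous of degree $2q$, we obtain
\[
\big\langle\rho(t),\ii\big((q+1)|Z|^{2q}g+q|Z|^{2q-2}Z^2\bar g\big)\big\rangle=0.
\]
Adding the same identity for $\ii Z$ removes the term with $\bar g$. The argument also applies to $\ii g$, so $|Z|^{2q}g\in\cG$.

Take $Z=\chi(1+\alpha e^{\ii x_j})$ with $\alpha\in\mathbb C$. Extracting the coefficients of $1$, $\alpha$ and $\bar\alpha$, we see that $\chi^{2q}g$ and $\chi^{2q}e^{\pm\ii x_j}g$ belong to $\cG$. By induction,
\[
\chi^{1+2qn}e^{\ii k\cdot x}\in\cG\qquad\text{for all }k\in\mathbb Z^d,\ n\ge|k|_1:=\textstyle\sum_j|k_j|.
\]
Thus the measure $\chi^{1+2q|k|_1}e^{-\ii k\cdot x}\rho(t)\,dx$ annihilates all polynomials in $\chi^{2q}$, and hence all bounded Borel functions of $\chi^{2q}$. Test it against $\chi^{-2q|k|_1}\mathbf 1_{\{\chi^{2q}>\eta\}}$ and let $\eta\to0$. This shows that all Fourier coefficients of $\chi\rho(t)$ vanish.

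So $\rho(t)=0$ near $\{x_1=c_0\}$ for all $t$. Lemma \ref{uc}, with $\Theta=\|a\|_\infty+(2q+1)\|u\|_\infty^{2q}$, gives $\rho_1=0$.
\end{proof}

\section{Long-time behaviour of the laws}
\subsection{Construction of a one-step coupling}
Fix $\lambda_1=(1+\lambda)/2$. In this section $u,u'$ denote initial states, and $w$ is the difference of the corresponding solutions.

\begin{lemma}\label{step}
Let $R\ge1$ and $\varepsilon\in(0,1)$. There are constants $\delta_0,C_0>0$, sets $G(u)\subset\cX$ with $\PP(G(u))\ge1-\varepsilon$ for $u\in\mathcal B_R$, and couplings $(\omega,\omega')$ of $\PP$ with itself, all depending measurably on $(u,u')\in H^1\times H^1$, with the following properties.

Unless $u,u'\in\mathcal B_R$ and $\|u-u'\|\le\delta_0$, we have $\omega'=\omega$.

If $u,u'\in\mathcal B_R$ and $\|u-u'\|\le\delta_0$, there is an event of probability at most $C_0\|u-u'\|$, called a rejection, outside which $\omega'=\omega+h$ with $h\in\cH$. Here $h=0$ if $\omega\notin G(u)$. If $\omega\in G(u)$, then
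\begin{equation}\label{contr}
\|S(u',\omega')-S(u,\omega)\|\le\lambda_1\|u-u'\|,\qquad|h|_\cH+\|w\|_{L^\infty L^2}\le C_0\|u-u'\|.
\end{equation}
\end{lemma}
\begin{proof}
Fix $u_*\in\mathcal B_R$. Let $\omega_*\in\cX_*$ satisfy $(u_*,\omega_*)\in\cD$; almost every path qualifies. By Proposition \ref{conseq}(i), there is $M$ with $\|J(I-P_M)\|<\lambda_1$. By Proposition \ref{dense}, the images under $-J$ of a basis of $P_ML^2$ can be approximated by elements of the range of $\cA$. This gives a real-linear map $\cR=\cR P_M:L^2\to\cH$ such that
\[
\|J+\cA\cR\|_{L^2\to L^2}<\lambda_1.
\]

Let $u,u'\in\mathcal B_R$ be close to $u_*$ in $L^2$, let $\omega$ be close to $\omega_*$, and take $h=\cR(u'-u)$. By Lemma \ref{wp}(ii), the solutions with data $(u,\omega)$ and $(u',\omega+h)$ exist on $[0,1]$. The coefficients of the linear equation for $w$ are close in $L^1L^\infty$ to those at $(u_*,\omega_*)$. By continuity of $J$ and $\cA$, \eqref{contr} holds, with a constant depending on $(u_*,\omega_*)$, whenever
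\[
\|u-u_*\|<r,\qquad\|u'-u_*\|<r,\qquad\|\omega-\omega_*\|_\cX<r,
\]
for some $r=r(u_*,\omega_*)>0$. The monotone function $t\mapsto\PP(\|\omega-\omega_*\|_\cX\le t)$ is differentiable almost everywhere. Decreasing $r$, we may assume that it is differentiable at $r$. Then, for some $C_*$,
\begin{equation}\label{shell}
\PP\big(\big|\|\omega-\omega_*\|_\cX-r\big|\le t\big)\le C_*t\qquad\text{for all }t>0.
\end{equation}

Since $\cX$ is separable, finitely many of these balls of $\cX$, say $O_1,\dots,O_n$, have a union $G$ of probability at least $1-\varepsilon$. Let $\cR_1,\dots,\cR_n$ be the associated operators and $r(u_*)$ the smallest radius. Cover the compact set $\mathcal B_R$ by finitely many $L^2$ balls with centres $u_*$ and radii $r(u_*)/2$. Let $\delta_0$ be the smallest of these radii.

For $u\in\mathcal B_R$, use the objects attached to the first ball that contains $u$, and put $G(u)=G$. For $u'\in\mathcal B_R$ with $\|u-u'\|\le\delta_0$, define
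\[
\Psi(\omega)=\omega+h_i\ \text{ on }\ U_i=O_i\setminus\bigcup_{j<i}O_j,\qquad h_i=\cR_i(u'-u),
\]
and $\Psi(\omega)=\omega$ outside $G$. For Borel $f$ with $|f|\le1$, the Cameron--Martin theorem and \eqref{shell} give
\begin{align*}
|\EE f(\Psi\omega)-\EE f(\omega)|
&\le\sum_i\Big(\big|\EE(\mathbf 1_{U_i}f)(\omega+h_i)-\EE(\mathbf 1_{U_i}f)(\omega)\big|+\PP\big(U_i\triangle(U_i-h_i)\big)\Big)\\
&\le C_0\|u-u'\|.
\end{align*}
The law of $\Psi\omega$ has a density $\varrho$ with respect to $\PP$, which is jointly measurable in $(u,u',\omega)$.

Draw $\omega$ from $\PP$. With probability $\min(1,1/\varrho(\Psi\omega))$, set $\omega'=\Psi\omega$. Otherwise declare a rejection, and draw $\omega'$ from the probability measure proportional to $(1-\varrho)_+\PP$. Then $\omega'$ has law $\min(\varrho,1)\PP+(1-\varrho)_+\PP=\PP$. A rejection has probability $\EE(1-\varrho)_+\le C_0\|u-u'\|$.
\end{proof}

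\subsection{Stability of the coupling over long times}
Iterating Lemma \ref{step} defines a pair $(u_k,u_k')$, driven by $(\omega_k,\omega_k')$, which we call the controlled coupling. Given the past, each of $\omega_k$ and $\omega_k'$ has law $\PP$. So each component is a copy of the solution at integer times. Put
\[
Y_k=A(u_k)+A(u_k')+\zeta_k+\zeta_k',\qquad\zeta_k'=\zeta(u_k',\omega_k').
\]
By \eqref{rec}, we can now fix $K\ge1$ and $C_3$ such that $C_3Y_k^K$ bounds three quantities: the exponent in \eqref{growth}, the factor of $\delta^\kappa$ in Proposition \ref{conseq}(ii), and $\|u_k-u_k'\|_{H^1}^2$. Put $\vartheta=1/(4K)$.

\begin{proposition}\label{stab}
One can choose $R$ and $\varepsilon$ in Lemma \ref{step}, and constants $\ell_*,\kappa_1>0$, such that the following holds. If $\ell\ge\ell_*$ and
\[
\big(A(u_0)+A(u_0')\big)^{2K}\le\ell,\qquad\|u_0-u_0'\|\le e^{-2\ell},
\]
then the controlled coupling satisfies
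\[
\PP\big(\|u_n-u_n'\|_{H^1}\le C\ell e^{-\kappa_1n}\ \text{ for all }n\ge0\big)\ge1-Ce^{-c\ell^\vartheta}.
\]
\end{proposition}
\begin{proof}
Take $\ell\ge1$. For $n\ge1$, put $L=n+\ell$. By Proposition \ref{lyap}(ii),
\[
\PP\Big(\max_{k<n}\zeta_k^{2K}>L^{1/4}\Big)\le2ne^{-cL^\vartheta}.
\]
The variables $\min(\zeta_k^{2K},L^{1/4})$ have conditional means at most $C$. By Azuma's inequality, their sum over $k<n$ exceeds $Cn+L$ with probability at most $e^{-\sqrt L/2}$. The same holds for $\zeta_k'$. By \eqref{rec} and Young's convolution inequality,
\[
\sum_{k<n}Y_k^{2K}\le C\ell+C\sum_{k<n}\big(\zeta_k^{2K}+\zeta_k'^{\,2K}\big).
\]
Summing the exceptional probabilities over $n$, we find that, outside an event of probability $Ce^{-c\ell^\vartheta}$,
\begin{equation}\label{budget}
\sum_{k<n}Y_k^{2K}\le C_4(n+\ell)\qquad\text{for all }n\ge1.
\end{equation}
The constant $C_4\ge1$ does not depend on $R$ or $\varepsilon$.

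Take $R=C_4/\varepsilon$. Call the step $k$ good if $u_k,u_k'\in\mathcal B_R$ and $\omega_k\in G(u_k)$, and bad otherwise. By \eqref{budget}, at most $\varepsilon(n+\ell)$ steps $k<n$ have a component outside $\mathcal B_R$. By Azuma's inequality, at most $2\varepsilon(n+\ell)$ other steps $k<n$ are bad, except with probability $e^{-\varepsilon^2(n+\ell)/2}$. So, outside a further event of probability $C_\varepsilon e^{-\varepsilon^2\ell/2}$, there are at most $3\varepsilon(n+\ell)$ bad steps before $n$, for every $n$. We work outside both events.

Define $d_0=\|u_0-u_0'\|$, and
\[
d_{k+1}=\lambda_1d_k\ \text{ on good steps},\qquad d_{k+1}=\exp(C_3Y_k^K)\,d_k\ \text{ on bad steps}.
\]
By the Cauchy--Schwarz inequality and \eqref{budget},
\[
d_n\le d_0\,\lambda_1^n\exp\Big((C_3+|\log\lambda_1|)\sqrt{3\varepsilon C_4}\,(n+\ell)\Big).
\]
Now fix $\varepsilon$ so small that the coefficient of $n+\ell$ is at most $\kappa_0:=\min(1,\frac12|\log\lambda_1|)$. This also fixes $R$, $\delta_0$ and $C_0$. We get
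\begin{equation}\label{dn}
d_n\le e^{-\ell-\kappa_0n}\qquad\text{for all }n.
\end{equation}
Choose $\ell_*$ with $e^{-\ell_*}\le\delta_0$.

The probability that a rejection occurs at some step $k$ with $\|u_k-u_k'\|\le e^{-\ell-\kappa_0k}$ is at most $Ce^{-\ell}$. Discard this event too. By induction, using \eqref{contr} on good steps and \eqref{growth} on bad ones, no rejection occurs and $\|u_k-u_k'\|\le d_k$ for all $k$.

On the $k$th step, the quantity $\delta$ of Proposition \ref{conseq}(ii) is at most $C_0d_k+d_{k+1}\le Ce^{-\ell-\kappa_0k}$. This is at most $1$ if $\ell_*$ is large. That proposition and \eqref{budget} give
\[
\|\nabla(u_{k+1}-u_{k+1}')\|^2\le\lambda^2\|\nabla(u_k-u_k')\|^2+C(k+\ell)e^{-\kappa\kappa_0k}.
\]
Since $\|u_0-u_0'\|_{H^1}^2\le C\ell$, the claim follows by iteration.
\end{proof}

\subsection{Unique ergodicity and mixing}
We can now prove the main result.

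\begin{theorem}\label{main}
Under Assumptions \ref{assa} and \ref{assn}, equation \eqref{SSE} has a unique invariant probability measure $\mu$ on $H^1$. There are $C,c,\theta>0$ such that
\[
\Big|\EE f(u(t))-\int f\,d\mu\Big|\le C\,(1+\|u_0\|_{H^1})\,e^{-ct^\theta}
\]
for all $u_0\in H^1$, all $t\ge0$, and all $f:H^1\to[-1,1]$ with Lipschitz constant at most $1$.
\end{theorem}
\begin{proof}
For a large integer $N$, put
\[
\ell_N=\kappa_1N/8,\qquad R_N=\ell_N^{1/(2K)}.
\]
Call a pair $(u,u')$ close if $\|u-u'\|_{H^1}\le e^{-2\ell_N}$, and moderate if $A(u)+A(u')\le R_N$. We define a coupling over a block of $N$ steps.

If the pair is close, we use the controlled coupling throughout the block. If it is also moderate, then by Proposition \ref{stab} it is close at the end of the block with probability at least $1-Ce^{-cN^\vartheta}$.

Suppose that the pair is not close. Fix $\ell_0\ge\max(\ell_*,4^{2K})$, independent of $N$, for which the probability in Proposition \ref{stab} is at least $1/2$. We proceed in three stages, and estimate the probabilities for a moderate initial pair.
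\begin{itemize}
\item Drive both components by the same noise for $\lfloor N/4\rfloor$ steps. For large $N$, the expectation of $A(u)+A(u')$ is then bounded by a constant. So both components lie in a fixed $\mathcal B_{R_0}$ with probability at least $1/2$.
\item Use the same noise for $n_0$ further steps. By Lemma \ref{irr} and the full support of $\PP$, we can choose $n_0$ and $p_1>0$, independent of $N$, such that with conditional probability at least $p_1$ both components end with $A\le2$ and $H^1$ norm at most $\frac12e^{-2\ell_0}$.
\item Use the controlled coupling for the remaining steps, of which there are at least $N/2$. With conditional probability at least $1/2$, the final distance in $H^1$ is at most $C\ell_0e^{-\kappa_1N/2}\le e^{-2\ell_N}$.
\end{itemize}
Thus a moderate pair that is not close becomes close with probability at least $p_0=p_1/4$.

Let $n$ be large, and write $n=r+N^2$ with $N=\lfloor\sqrt n\rfloor$. Starting from $(u_0,u_0')$, use the same noise for $r$ steps, and then run $N$ blocks. By \eqref{rec},
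\[
A(u_k)\le e^{-\nu k}A(u_0)+\sum_{i<k}e^{-\nu(k-1-i)}\zeta_i.
\]
By Jensen's inequality, the last sum has a Gaussian tail, uniformly in $k$. Put $\bar A=A(u_0)+A(u_0')$. At any time $k\ge N$, the pair therefore fails to be moderate with probability at most
\[
C\bar Ae^{-\nu N}+Ce^{-cR_N^2}\le C\bar Ae^{-cN^\vartheta}.
\]
Let $\pi_j$ be the probability that the pair is not close after $j$ blocks. For $j\ge1$,
\[
\pi_{j+1}\le(1-p_0)\pi_j+C\bar Ae^{-cN^\vartheta}.
\]
Hence $\pi_N\le C\bar Ae^{-cN^\vartheta}$. For $f$ as in the statement,
\[
|\mathcal P_nf(u_0)-\mathcal P_nf(u_0')|\le2\pi_N+e^{-2\ell_N}.
\]
With $\theta=\vartheta/2$, we obtain
\begin{equation}\label{two}
|\mathcal P_tf(u_0)-\mathcal P_tf(u_0')|\le C\big(A(u_0)+A(u_0')\big)e^{-ct^\theta}
\end{equation}
for large integers $t$. It is trivial for bounded $t$. It extends to all $t\ge0$ by the Markov property and the bound $\EE A(u(r))\le A(u_0)+C$.

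The same bound and \eqref{two} give $|\mathcal P_{t+r}f(0)-\mathcal P_tf(0)|\le Ce^{-ct^\theta}$ for all $r\ge0$. So the laws of the solution started from $0$ form a Cauchy family for the dual-Lipschitz distance on $H^1$, which is complete. Their limit $\mu$ is invariant by the Feller property, and
\[
\Big|\mathcal P_tf(0)-\int f\,d\mu\Big|\le Ce^{-ct^\theta}.
\]
Together with \eqref{two} and $A(u_0)\le C(1+\|u_0\|_{H^1})$, this proves the stated estimate.

Finally, let $\mu'$ be any invariant probability measure on $H^1$. By dominated convergence, $\int f\,d\mu'=\int\mathcal P_tf\,d\mu'\to\int f\,d\mu$ for all bounded Lipschitz $f$. Hence $\mu'=\mu$.
\end{proof}

\begin{remark}
Theorem \ref{main} includes constant damping and a noise on $d+1$ Fourier modes. For the cubic equation on $\T^3$, it then gives a rate faster than every polynomial; compare \cite{LLS}.
\end{remark}

\begin{remark}
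We do not obtain an exponential rate. The exponent in \eqref{growth} grows like a high power of $A$, while $A$ is only known to have Gaussian tails. For $d\ge2$, we also do not treat a damping supported in an arbitrary open set. The geometry of $a$ enters through \eqref{X}, which is used both in Proposition \ref{lyap} and in Proposition \ref{rco}.
\end{remark}

\end{document}
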